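\documentclass[12pt]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\calC}{{\mathcal{C}}}
\newcommand{\calD}{{\mathcal{D}}}
\newcommand{\calZ}{{\mathcal{Z}}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\hb}{\bar h}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\begin{center}
\begin{Large}
Universal limits on ionization energies \\ and bandgaps of Coulomb matter
\end{Large}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.} We ask how large the ionization energy and the bandgap of a material can be made by choosing its nuclear charge distribution. For the full many-electron Schr\"odinger equation we prove that the ionization energy of every neutral system is at most an absolute constant, whatever the number, charges and positions of the nuclei. Such a bound was previously known for single atoms. Removing $m$ electrons costs at most $Cm^{7/3}$, and this exponent is optimal. For electrons confined to an arbitrary region, the fundamental gap is at most $C(1+\delta^{-4})$ as soon as the region contains one nucleus-free ball of radius $\delta$. The corresponding bounds hold for the HOMO energy and the HOMO-LUMO gap in Kohn-Sham theory. The proofs rest on removing an electron chosen according to a regularized equilibrium measure of the instantaneous electron configuration.

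\section{Introduction}
In the inverse design of materials one prescribes an electronic property and looks for nuclei which produce it. Friesecke and Kniely \cite{FK18} formulated this as an optimal control problem for the Kohn-Sham equations, the control being an arbitrary nonnegative measure $\mu$ of nuclear charge. They proved that optimal controls exist for each fixed number of electrons, and asked which range of bandgaps can be engineered. Their existence theory was extended to positive ions in $\R^3$ in \cite{FG19}.
\\[2mm]
Existence theory does not tell us whether more nuclei, heavier nuclei or cleverer arrangements allow ever larger gaps. Experience suggests that they do not: no known neutral substance holds its outermost electron more tightly than helium. The mathematical difficulty is that the quantity in question is a difference of order one between total energies which grow without bound with the size and the charges of the system.
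\\[2mm]
Even for one nucleus of charge $Z$, boundedness of the ionization energy was a long-standing part of the ionization conjecture. Seco, Sigal and Solovej \cite{SSS90} obtained a bound growing like a power of $Z$; see \cite{Iv12} for semiclassical results on heavy molecules. Solovej \cite{So03} proved a uniform bound for Hartree-Fock atoms. Recent preprints by OpenAI give a uniform bound for Schr\"odinger atoms \cite{OA26a}, and show that removing $m$ electrons from an atom costs asymptotically a constant times $m^{7/3}$ when $1\ll m\ll Z$ \cite{OA26b}. The molecular theorem of \cite{OA26a} concerns the excess charge, which it bounds by a constant times the number of nuclei. For molecules in the orbital-free Thomas-Fermi-Dirac-von Weizs\"acker model, Wu \cite{Wu26} bounds the removal energy by $C(1+m^{7/3})$, with $C$ depending on the number of nuclei.
\\[2mm]
A limit on the design of materials requires constants which do not depend on $\mu$ at all. Let $E_N$ be the Schr\"odinger ground state energy of $N$ electrons, $Z$ the mass of $\mu$, and $q=(Z-N)_+$. We prove the following.
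\begin{itemize}
\item[--] For every $\mu$ and $N$, with an absolute constant $C$ (Theorem \ref{T:ion}),
$$
   E_{N-1}-E_N\le C\,\frac{(1+q)^2}{\min\{N,1+q\}^{2/3}} .
$$
Thus one constant bounds the ionization energies, electron affinities and discrete excitation energies of all neutral systems in $\R^3$ (Corollary \ref{C:neutral}).
\item[--] If $N\ge Z$ and the electrons are confined to any region containing a nucleus-free ball of radius $\delta$, then (Theorem \ref{T:gap})
$$
   E_{N+1}+E_{N-1}-2E_N\le C(1+\delta^{-4}).
$$
\item[--] The same bounds hold for minus the HOMO energy and for the HOMO-LUMO gap. So the optimal value of the bandgap problem of \cite{FK18} is bounded independently of the number of electrons.
\end{itemize}
The proofs use neither Thomas-Fermi theory nor the results just cited. As in Lieb's bound on negative ions \cite{Li84}, we test the eigenvalue equation with a weight which selects an electron to be removed. As in \cite{Si82, LSST88}, the selection depends on the positions of all the electrons. The new ingredient is the weight. We regard the electrons of a given configuration as small conductors held at potential one, and weight each by the charge it then carries. In a neutral system, the weighted electrostatic attraction cancels up to self-interaction terms. By a maximum principle, the localization error due to these nonlocal weights is no larger than that of a local cut-off at the distance to the $k^{th}$ nearest electron. For large but fixed $k$, the Pauli principle absorbs this error.

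\section{Ionization energy and bandgap as control goals}
The electrons occupy a nonempty open set $\Omega\subseteq\R^3$. The control $\mu$ is any nonnegative, compactly supported Radon measure on $\R^3$ of mass $Z>0$. We write $Gf=|\cdot|^{-1}*f$ and $V=G\mu$. Averaging the hydrogenic ground state bound over $\mu/Z$ gives
\be \label{hyd}
   -\alpha\Delta-V\ge -Z^2/(4\alpha) \;\;\; (\alpha>0).
\ee

\subsection{Schr\"odinger equation}
Let $E_N$ be the infimum of the quadratic form of
$$
   H_N=\sum_{j=1}^N\Bigl(-\frac12\Delta_j-V(x_j)\Bigr)+\sum_{i<j}\frac1{|x_i-x_j|}
$$
over normalized antisymmetric functions in $H^1_0(\Omega^N;(\C^2)^{\otimes N})$, and let $E_0=0$. The {\it ionization energy}, {\it electron affinity} and {\it fundamental gap} are
\be \label{IA}
   I=E_{N-1}-E_N, \;\;\; A=E_N-E_{N+1}, \;\;\; g=I-A.
\ee
The energies for $\Omega\cap B(0,r)$ converge to those for $\Omega$ as $r\to\infty$, so in the proofs of both theorems we may assume that $\Omega$ is bounded. A normalized ground state $\Psi$ then exists. We denote its density by $\rho$, and expectations with respect to $|\Psi|^2$ by $\av{\,\cdot\,}$.

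\subsection{Kohn-Sham equations}
Here, as in \cite{FK18}, $\Omega$ is bounded and $N=2n$. We consider any orthonormal $\phi_1,...,\phi_n\in H^1_0(\Omega)$ solving
\be \label{KS}
   H_\rho\phi_i:=\Bigl(-\frac12\Delta-V+G\rho+v_{xc}(\rho)\Bigr)\phi_i=\eps_i\phi_i, \;\;\; \rho=2\sum_{i=1}^n|\phi_i|^2 .
\ee
Following \cite{FK18}, we assume that $v_{xc}$ is continuous and
\be \label{xc}
   |v_{xc}(\rho)|\le c_{xc}(1+\rho^{p-1}) \;\; \mbox{ for some } 1\le p<\tfrac53 .
\ee
Ground states are included, but minimality is not needed. The HOMO energy is $\eps_H=\max_i\eps_i$. The LUMO energy $\eps_L$ is the infimum of $\av{\chi,H_\rho\chi}$ over normalized $\chi\in H_0^1(\Omega)$ orthogonal to all $\phi_i$. In this model we put
\be \label{IAKS}
   I=-\eps_H, \;\;\; A=-\eps_L, \;\;\; g=I-A=\eps_L-\eps_H .
\ee

In both models, $U=G\rho-V$ is the mean electrostatic potential energy of an electron. Constants $c,C>0$ are absolute, except that in the Kohn-Sham model they may depend on $c_{xc}$ and $p$.

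\section{Screened weights} \label{S:weights}
This section contains only classical potential theory. The measure $\nu$ below will later be $\sum_j\delta_{x_j}$ or $\rho\,dx$. Three parameters $k,t,\tau$ appear, and {\it constants do not depend on them} until $k$ and $\tau$ have been fixed in Lemma \ref{L:removal}.

\subsection{Analytic set-up}
a) electronic length: let $k\ge2$ be an integer. Let $\nu\ge0$ be a compactly supported measure of mass $N>k$ whose atoms have mass at most one. With $B(x,r)$ the open ball, put
$$
   \ell(x)=\tfrac1{10}\sup\{r : \nu(B(x,r))\le k\}, \;\;\; B_x=B(x,\ell(x)).
$$
Then $\ell$ is $\frac1{10}$-Lipschitz and $\inf\ell>0$. Hence $\frac12\le\ell(y)/\ell(x)\le\frac32$ whenever $|x-y|\le5\ell(x)$. In particular $y\in B_x$ implies $|x-y|<2\ell(y)$, so
\be \label{overlap}
   \nu(\{x : y\in B_x\})\le k \;\; \mbox{ for all } y.
\ee
b) nuclear length: put
$$
   \lambda(x)=\sup\{r : r\mu(B(x,r))\le1\}\ge 1/Z, \;\;\; a=\min\{\ell,\lambda\}.
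$$
Both functions are $1$-Lipschitz, and
\be \label{nuc}
   \mu(B(x,a(x)))\le 1/a(x), \qquad \mu(B_x)\ge1/a(x) \; \mbox{ if } a(x)<\ell(x).
\ee
c) smearing: fix a smooth radial probability density $\sigma$ supported in the unit ball, and put
$$
   \sigma_x(y)=\ell(x)^{-3}\sigma\bigl((y-x)/\ell(x)\bigr), \;\;\; \bar u(x)=\int\sigma_x u .
$$
By Newton's theorem $G\sigma_x(y)\le|x-y|^{-1}$, with equality for $y\notin B_x$. Also $G\sigma_x\le C/\ell(x)$.
\\[1mm]
d) applied potential: $h_0$ denotes either the constant $1$, or $Gf$ for a smooth compactly supported probability density $f$.

\subsection{The screening function}
Let $\calC=\{u\in C^2(\R^3) : u\ge0, \; \Delta u\le\ell^{-2}u\}$.

\begin{lemma} \label{L:harnack} (Harnack inequality) For $u\in\calC$,
\be \label{harnack}
   \ell(x)^{-3}\int_{B(x,3\ell(x))}u\le C\inf_{B_x}u .
\ee
Consequently $\inf_{B_x}u\le\bar u(x)\le C\inf_{B_x}u$ and $|\nabla\bar u|\le C\bar u/\ell$, and $\bar u(y)$ is comparable to $\bar u(x)$ for $y\in B_x$.
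\end{lemma}
{\bf Proof} Let $y\in B_x$ and $\kappa=2/\ell(x)$. On $B(y,4\ell(x))$ we have $\Delta u\le\kappa^2u$. So the spherical means $m(r)$ of $u$ about $y$ satisfy $(rm)''\le\kappa^2rm$, whence $m(r)\le u(y)\sinh(\kappa r)/(\kappa r)\le Cu(y)$ for $r\le4\ell(x)$. This proves \eqref{harnack}. The rest follows because $\sigma_x$ is supported in $B_x$ and $\sigma_x+\ell(x)|\nabla_x\sigma_x|\le C\ell(x)^{-3}$. \qed
\\[2mm]
The charge induced on an electron must be radial about it, so that Newton's theorem applies. This makes the screening equation nonlocal. For weak screening it nevertheless obeys a maximum principle.

\begin{lemma} \label{L:pos} (Positivity) There is an absolute constant $\tau_0\in(0,1]$ with the following property. Let $\omega\ge0$ be a finite compactly supported measure with $\int_{\{x : y\in B_x\}}\ell^{-1}d\omega\le2\tau_0$ for all $y$, and let $Ku=\int\bar u(x)\,\sigma_x\,d\omega(x)$. Then $1+GK$ is invertible on $C_b(\R^3)$, and $(1+GK)^{-1}h_0$ is a strictly positive element of $\calC$.
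\end{lemma}
{\bf Proof} The operator $GK$ is compact on $C_b$. If $u+sGKu=0$ with $s\ge0$, then $\int\bar u^2d\omega+s\av{Ku,GKu}=0$. Both terms are nonnegative, so $Ku=0$ and $u=0$. Hence $h_s=(1+sGK)^{-1}h_0$ exists, is smooth, and depends continuously on $s\in[0,1]$ in $C_b$. It satisfies
$$
   \Delta h_s=4\pi sKh_s+\Delta h_0\le4\pi sKh_s .
$$
By Lemma \ref{L:harnack} we can choose $\tau_0$ so that $4\pi Ku\le\frac12\ell^{-2}u$ for all $u\in\calC$.

The set of $s$ with $h_s\in\calC$ is closed and contains $0$. We show that it is open. If $h_s\in\calC$, its zero set is open by \eqref{harnack}, so $h_s>0$. Let $\Sigma$ be a compact set containing $B_x$ for all $x\in\mbox{supp}\,\omega$. The strict inequalities $h_s>0$ and $4\pi sKh_s<\ell^{-2}h_s$ on $\Sigma$ persist for $s'$ near $s$. Outside $\Sigma$, the function $h_{s'}$ is superharmonic with a nonnegative limit at infinity, hence nonnegative. Thus $h_{s'}\in\calC$. \qed
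\\[2mm]
From now on let $0<\tau\le\tau_0$, $0<t\le\tau/k$ and $\omega=ta\nu$. This is admissible by \eqref{overlap}. We define the {\it screening function} $h$ and the {\it weight} $w$ by
\be \label{h}
   h=(1+GK)^{-1}h_0, \;\;\; w=ta\hb, \;\;\; \mbox{ so that } \;\; h_0-h=\int w(x)\,G\sigma_x\,d\nu(x).
\ee
In particular $0<h\le h_0$. Our estimates involve the five quantities
$$
   Q=\int w\,d\nu, \qquad S=\int\frac{w}{a^2}\,d\nu=t\int\frac{\hb}{a}\,d\nu, \qquad Y=\int\hb\,d\nu,
$$
$$
   M=\int h\,d\mu, \qquad D=\int h_0\,d\mu-\int\hb_0\,d\nu .
$$
Here $Q$ is the total weight and $S$ will measure the localization error. For $h_0=1$ we have $D=Z-N$. We also put $Rf=(1+GK)^{-1}Gf$ for $f\in C_c^\infty$, and $R(x,y)=\av{\sigma_x,R\sigma_y}$. By Lemma \ref{L:pos}, $R\sigma_y\in\calC$.

\begin{lemma} \label{L:green} (Bounds on the screened Green function) $R$ is symmetric, and: \\[1mm]
a) $t\int a(x)R(x,y)\,d\nu(x)\le1$ for all $y$. If $h_0=Gf$, then $Q\le1$. \\[1mm]
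b) $\ell(x)\hb(x)R(x,y)\le C\hb(y)$ for all $x,y$.
\end{lemma}
{\bf Proof} Symmetry follows from that of $G$ and $K$. For a probability density $f\in C_c^\infty$, the function $Rf=G(f-KRf)$ is positive. Its behaviour at infinity forces $\int KRf\le1$, which gives both claims in a).

For b), let $h'>0$ be the solution given by Lemma \ref{L:pos} for the measure $\omega+\tau_0\ell(x)\delta_x$. Then $h'=h-\tau_0\ell(x)\hb'(x)R\sigma_x$. Pairing with $\sigma_x$ and using $R(x,x)\le\av{\sigma_x,G\sigma_x}\le C/\ell(x)$ gives $\hb'(x)\ge c\hb(x)$. Pairing with $\sigma_y$ and using $h'>0$ gives b). \qed

\subsection{Estimates for the weights}
If the electrons were evenly spread, their density would be comparable to $k\ell^{-3}$. This fails in the empty space around clusters. The next lemma shows that a lower bound survives after integration against $\hb/\ell$.

\begin{lemma} \label{L:hardy} (Hardy-type inequality)
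$$
   t\int_{\R^3}\frac{\hb}{\ell^4}\,dy\le\frac{Ct}{k}\int\frac{\hb}{\ell}\,d\nu\le\frac Ck\,S .
$$
\end{lemma}
{\bf Proof} Choose an absolute $\theta>0$ such that a closed ball of radius $10$ is covered by at most $1/\theta$ open balls of radius $\frac12$ centred in it. Call $z$ {\it crowded} if $\nu(B_z)\ge\theta k$.

Every $x$ lies within $20\ell(x)$ of a crowded point. Indeed, the closed ball of radius $10\ell(x)$ about $x$ has mass at least $k$, so it contains a point $x'$ with $\nu(B(x',\ell(x)/2))\ge\theta k$. If $\ell(x')\ge\ell(x)/2$, then $x'$ is crowded. Otherwise we repeat the step from $x'$. The process stops because $\inf\ell>0$.

The crowded points form a bounded set. Let $\calZ$ be a maximal, necessarily finite, set of crowded points with disjoint balls $B_z$. Each crowded $z'$ is within $3\ell(z')$ of $\calZ$. So for every $y$ there is $z\in\calZ$ with $|y-z|+\ell(z)\le C\ell(y)$. Conversely, $\ell(y)\le|y-z|+\ell(z)$ for all $z$. Therefore
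$$
   \zeta=\max_{z\in\calZ}\zeta_z, \;\;\; \zeta_z(y)=\bigl(|y-z|^2+\ell(z)^2\bigr)^{-1},
$$
satisfies $c\ell^{-2}\le\zeta\le C\ell^{-2}$.

We have $\Delta\zeta_z=2\zeta_z^2-8\ell(z)^2\zeta_z^3$, which is at least $\zeta_z^2$ outside $B(z,3\ell(z))$. The Laplacian of a finite maximum of smooth functions is, as a distribution, at least that of the function attaining the maximum. Hence
$$
   \Delta\zeta\ge\zeta^2-8\sum_{z\in\calZ}\ell(z)^{-4}\,1_{B(z,3\ell(z))}.
$$
We test this with $h$ times a cut-off at radius $r\to\infty$. The cut-off errors are $O(1/r)$, since $h$ is bounded and $\zeta,|\nabla h|=O(|y|^{-2})$. Using $\Delta h\le4\pi Kh$ and Lemma \ref{L:harnack}, we get
$$
   c\int\frac{\hb}{\ell^4}\le4\pi\int\zeta\,Kh+C\sum_{z\in\calZ}\frac{\hb(z)}{\ell(z)}
   \le Ct\int\frac{\hb}{\ell}\,d\nu+\frac{C}{\theta k}\sum_{z\in\calZ}\int_{B_z}\frac{\hb}{\ell}\,d\nu .
$$
The lemma follows, because the $B_z$ are disjoint, $t\le1/k$, and $a\le\ell$. \qed

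\begin{lemma} \label{L:nuclei} (Attraction by the nuclei) Let $V_a(x)=\int_{|x-y|<a(x)/2}|x-y|^{-1}d\mu(y)$. \\[1mm]
a) $S_{nuc}:=t\int_{\{a<\ell\}}\hb\, a^{-1}d\nu\le C\tau M$. \\[1mm]
b) $\int wV\,d\nu\le\int h_0\,d\mu-(1-C\tau)M+\int wV_a\,d\nu$. \\[1mm]
c) For any $1$-Lipschitz function $a\le\lambda$ with $\inf a>0$, and any $u\in H^1(\R^3)$,
$$
   \int V_a|u|^2\le\frac14\int|\nabla u|^2+3\int\frac{|u|^2}{a^2}.
$$
\end{lemma}
{\bf Proof} By Lemma \ref{L:harnack} and \eqref{overlap},
\be \label{M}
   t\int\hb(x)\mu(B_x)\,d\nu(x)\le Ct\int\!\!\int_{B_x}h\,d\mu\,d\nu(x)\le C\tau M .
\ee
With \eqref{nuc} this gives a). By Newton's theorem, $V(x)\le\bar V(x)+V_a(x)+2\mu(B_x)/a(x)$. By \eqref{h}, $\int w\bar V\,d\nu=\int(h_0-h)\,d\mu$. So \eqref{M} also gives b).

For c), put $\xi_y(x)=\min\{1,(2-2|x-y|/a(x))_+\}$, so that $|\nabla\xi_y|\le4/a$. Integrating by parts with $\mbox{div}\frac{x-y}{|x-y|}=\frac2{|x-y|}$ gives
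$$
   \int\frac{\xi_y|u|^2}{|x-y|}\,dx\le\int_{|x-y|<a(x)}\Bigl(|u||\nabla u|+\frac{2|u|^2}{a}\Bigr)dx .
$$
Now integrate against $d\mu(y)$, and use $\mu(B(x,a(x)))\le1/a(x)$ and $|u||\nabla u|/a\le\frac14|\nabla u|^2+|u|^2/a^2$. \qed

\begin{lemma} \label{L:size} (Size of the weights) We have $tY\le\sqrt{SQ}$. If $h_0=1$, then also
$$
   \sqrt{SQ}\ge c\min\{tN,\,(tk)^{-1/2}\}.
$$
\end{lemma}
{\bf Proof} The first claim is the Cauchy-Schwarz inequality. Let $h_0=1$. Fix $y$ and $L>0$, and put $s(x)=|x-y|+\ell(x)$. Then $G\sigma_x(y)\le C/s(x)$. Since $h\le1$, \eqref{overlap} gives
$$
   \int_{\{s\le L\}}\frac{wa^2}{s^2}\,d\nu\le t\int_{\{s\le L\}}\frac{\ell^3}{s^2}\,d\nu
   \le Ct\int_{\{s\le L\}}\int_{B_x}\frac{dz}{|z-y|^2}\,d\nu(x)\le CtkL .
$$
Splitting the integral in \eqref{h} at $s=L$ and using Cauchy-Schwarz, we find $1-h(y)\le CQ/L+C(tkSL)^{1/2}$. Optimizing over $L$ gives $1-h\le C(tkSQ)^{1/3}$. So either $SQ\ge c/(tk)$, or $h\ge\frac12$ everywhere, in which case $\sqrt{SQ}\ge tY\ge tN/2$. \qed

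\section{Ionization energies}
\subsection{Removing an electron}
Let $N>k$, and consider first the Schr\"odinger model. For each configuration $X=(x_1,...,x_N)$ of distinct points we apply Section \ref{S:weights} with $\nu=\sum_j\delta_{x_j}$, keeping $h_0$ independent of $X$. The functions $\ell,a,h,w$ then depend symmetrically on $X$. We write $\ell_j,a_j,\hb_j,w_j$ for the values at $x_j$, and put $\sigma_j=\sigma_{x_j}$, $R_{ij}=R(x_i,x_j)$ and $F_j=\sqrt{w_j}$.

\begin{lemma} \label{L:fisher} (Localization error) For almost every $X$,
$$
   \sum_{i,l=1}^N|\nabla_{x_l}F_i|^2\le CS, \qquad
   |\nabla_{x_l}\hb(y)|\le C\Bigl(\frac1{\ell(y)}+\frac1{\ell_l}\Bigr)\hb(y) \;\; \mbox{ for fixed } y.
$$
\end{lemma}
{\bf Proof} First regard the triples $\theta_j=(x_j,\ell_j,a_j)$ as independent parameters of $K=\sum_jta_j|\sigma_j\rangle\langle\sigma_j|$. The solution $h$ depends smoothly on them. Let $\partial$ be the derivative with respect to a component of $\theta_j$. Then $\partial h=-R((\partial K)h)$. By Lemma \ref{L:harnack}, the function $(\partial K)h$, which is supported in $B_{x_j}$, is bounded by $Ct\hb_j\ell_j^{-3}$. The symmetry of $R$ and Lemma \ref{L:harnack} for $R\sigma_y$ give
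\be \label{dh}
   |\av{\sigma_y,\partial h}|\le Ct\hb_jR(x_j,y), \;\; \mbox{ and hence } \;\;
   |\partial w_i|\le Ct\hb_j\,(\delta_{ij}+ta_iR_{ij}).
\ee
The diagonal term satisfies $(t\hb_j)^2/w_j=t\hb_j/a_j$, the $j^{th}$ summand of $S$. The other term is smaller by a factor $1/k$, by Lemma \ref{L:green}:
\be \label{indirect}
   \sum_i\frac{(t\hb_j\,ta_iR_{ij})^2}{w_i}=t^2\hb_j\sum_ita_iR_{ij}\,\frac{\hb_jR_{ij}}{\hb_i}\le\frac{Ct^2\hb_j}{\ell_j}\le\frac Ck\,\frac{t\hb_j}{a_j}.
\ee

Next we apply the chain rule. Each $\theta_j$ is a Lipschitz function of $X$ with an absolute constant. For almost every $X$ all interparticle distances are distinct. Then $\theta_j$ depends locally only on $x_j$ and on its $k^{th}$ nearest neighbour. Let $J_l$ consist of $l$ and of those $j$ whose $k^{th}$ nearest neighbour is $x_l$. Each $j$ belongs to two of these sets.

Moreover $|J_l|\le Ck$, by an argument of Stone \cite{St77}. Cover $\R^3$ by a fixed number of cones with vertex $x_l$ and angular diameter less than $\pi/3$. Among the points $x_j$, $j\in J_l\setminus\{l\}$, in one cone, the one farthest from $x_l$ is closer to all the others than to $x_l$. So the cone contains at most $k$ of them.

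By \eqref{dh} and Cauchy-Schwarz,
$$
   |\nabla_{x_l}w_i|^2\le C(t\hb_i)^2\,1_{\{i\in J_l\}}+Ck\sum_{j\in J_l}(t\hb_j\,ta_iR_{ij})^2 .
$$
Dividing by $w_i$, summing over $i,l$ and using \eqref{indirect} proves the first claim.

For the second, the dependence of $\sigma_y$ on $\ell(y)$ contributes at most $C\hb(y)/\ell(y)$. By \eqref{dh} and Lemma \ref{L:green} b), the variation of $h$ contributes at most $Ct\hb(y)\sum_{j\in J_l}\ell_j^{-1}$. This is at most $C\hb(y)/\ell_l$, because $\ell_l\le2\ell_j$ for $j\in J_l$ and $t|J_l|\le C$. \qed
\\[2mm]
The $F_j$, and the functions $\Theta$ in the next proof, are bounded on $\Omega^N$ and locally Lipschitz away from collisions. By Lemma \ref{L:fisher} their gradients are bounded by a system-dependent multiple of $1+\sum_{i<j}|x_i-x_j|^{-1}$. Smooth functions vanishing near collisions are dense in $H^1_0(\Omega^N)$, so Hardy's inequality shows that $F_j$ and $\Theta$ are bounded multipliers of this space. In particular $\av S$ and
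$$
   T=\sum_j\|\nabla_j(F_j\Psi)\|_2^2
$$
are finite, and $\sum_j\int w_j|\nabla_j\Psi|^2\le2T+C\av S$.

\begin{lemma} \label{L:pauli} (Weighted exclusion principle) For each $\Lambda\ge1$ there is $k_\Lambda$ such that for $k\ge k_\Lambda$,
\be \label{pauli}
   \av S\le\frac C\Lambda\bigl(T+\av S\bigr)+C\tau\av M ,
\ee
with $C$ independent of $\Lambda$.
\end{lemma}
{\bf Proof} We use local exclusion in the manner of \cite{DL67}. Let $k_\Lambda=2\sum_i(\Lambda-e_i)_+$, where the $e_i$ are the Neumann eigenvalues of $-\Delta$ on the unit ball. For antisymmetric $\Phi\in H^1$, each Neumann eigenfunction of $B(y,r)$ is occupied at most twice. Hence
\be \label{neumann}
   \sum_j\int1_{B(y,r)}(x_j)|\nabla_j\Phi|^2\ge\frac1{r^2}\int\Bigl(\Lambda\sum_j1_{B(y,r)}(x_j)-k_\Lambda\Bigr)|\Phi|^2 .
\ee
Fix a smooth function $\beta$ with values in $[0,1]$, supported in $[2,16]$ and equal to $1$ on $[4,8]$. We apply \eqref{neumann} to $\Phi=\Theta\Psi$, where
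$$
   \Theta=\beta(\ell(y)/r)\,\hb(y)^{1/2}
$$
is symmetric in $X$. We then integrate with respect to $tr^{-3}dy\,dr$ over the set $\{(y,r) : \lambda(y)\ge2r\}$, which does not depend on $X$.

If $\lambda(y)\ge2r$, $2\le\ell(y)/r\le16$ and $x_j\in B(y,r)$, then $r\le a_j\le\ell_j\le17r$, and $\hb(y)$ is comparable to $\hb_j$. Also $|\nabla_j\Theta|^2\le C\hb_j/r^2$, by Lemma \ref{L:fisher}. So the integrated left hand side of \eqref{neumann} is at most
$$
   C\sum_j\int w_j|\nabla_j\Psi|^2+C\av S\le C(T+\av S).
$$

If $a_j=\ell_j$, then all pairs with $\ell_j/7\le r\le\ell_j/5$ and $y\in B(x_j,r)$ satisfy $\lambda(y)\ge2r$ and $\beta(\ell(y)/r)=1$. So the positive term on the right contributes at least $c\Lambda\av{S-S_{nuc}}$. By Lemma \ref{L:hardy}, the negative term has size at most
$$
   Ck_\Lambda\Bigl\langle t\int\hb\,\ell^{-4}dy\Bigr\rangle\le\frac{Ck_\Lambda}{k}\av S\le C\av S .
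$$
Lemma \ref{L:nuclei} a) completes the proof. \qed
\\[2mm]
In the Kohn-Sham model we apply Section \ref{S:weights} once, with $\nu=\rho\,dx$, and the brackets $\av{\,\cdot\,}$ are to be ignored. Here we use the Lieb-Thirring inequality \cite{LT75}: $\int\rho_\gamma^{5/3}\le C\,\mbox{tr}(-\Delta\gamma)$ for operators $0\le\gamma\le1$ on $L^2(\R^3)$ with density $\rho_\gamma$. It implies, for Lipschitz $F\ge0$,
\be \label{LT}
   \int F^2\rho^{5/3}\le C\sum_i\|\nabla(F\phi_i)\|_2^2+C\int|\nabla F|^2\rho .
\ee
Indeed, applying it to the orbitals $\min\{1,(F/s-1)_+\}\phi_i$ gives
$$
   \int_{\{F\ge2s\}}\rho^{5/3}\le C\sum_i\int_{\{F>s\}}|\nabla\phi_i|^2+Cs^{-2}\int_{\{s<F<2s\}}|\nabla F|^2\rho ,
$$
and \eqref{LT} follows on integrating with respect to $s\,ds$. By \eqref{xc}, $|v_{xc}|\le\eta\rho^{2/3}+C_\eta$ for every $\eta>0$. Hence
\be \label{xcbd}
   \int F^2\rho\,|v_{xc}(\rho)|\le\frac14\sum_i\|\nabla(F\phi_i)\|_2^2+\int|\nabla F|^2\rho+c_*\int F^2\rho ,
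\ee
with $c_*$ depending only on $c_{xc}$ and $p$. In the Schr\"odinger model we put $c_*=0$.

\begin{lemma} \label{L:removal} (Removal inequality) There are absolute constants $k$ and $\tau$ such that in both models, for $N>k$, $0<t\le\tau/k$ and either choice of $h_0$,
\be \label{removal}
   (I-c_*)\av Q+\av S\le\av D+2\av Y .
\ee
\end{lemma}
{\bf Proof} {\it Schr\"odinger model.} Since $H_N$ commutes with permutations, the equation for $\Psi$ may be tested with $F_j^2\Psi$. This gives
$$
   \av{F_j\Psi,(H_N-E_N)F_j\Psi}=\tfrac12\av{|\nabla_XF_j|^2}.
$$
Write $H_N=H_{N-1}-\frac12\Delta_j+\sum_{i\ne j}|x_i-x_j|^{-1}-V(x_j)$, with $H_{N-1}$ acting on the other electrons. As $F_j\Psi$ is antisymmetric in those, we may use $H_{N-1}\ge E_{N-1}$. Summing over $j$ and applying Lemma \ref{L:fisher},
\be \label{tested}
   I\av Q+\frac12T+\Bigl\langle\sum_{i\ne j}\frac{w_j}{|x_i-x_j|}-\sum_jw_jV(x_j)\Bigr\rangle\le C\av S .
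\ee
We smear the charges as Onsager did \cite{On39}. Newton's theorem gives $|x_i-x_j|^{-1}\ge\av{\sigma_i,G\sigma_j}$, and the self-interaction satisfies $w_i\av{\sigma_i,G\sigma_i}\le Ct\hb_i\le\hb_i$ for small $\tau$. By \eqref{h},
$$
   \sum_{i\ne j}\frac{w_j}{|x_i-x_j|}\ge\int\hb_0\,d\nu-2Y .
$$
For the attraction we use Lemma \ref{L:nuclei} b). With the other electrons fixed, $a_j$ is a $1$-Lipschitz function of $x_j$. So part c) applies to $F_j\Psi$ in this variable and gives $\av{\sum_jw_jV_a(x_j)}\le\frac14T+3\av S$. For small $\tau$, \eqref{tested} therefore implies
\be \label{almost}
   (I-c_*)\av Q+\tfrac18T+\tfrac12\av M\le\av D+2\av Y+C_1\av S ,
\ee
with $C_1$ independent of $k,t,\tau$. Now choose $\Lambda$ large, then $k\ge k_\Lambda$, and $\tau$ small, so that \eqref{pauli} yields $(C_1+1)\av S\le\frac18T+\frac12\av M$. This proves \eqref{removal}.

{\it Kohn-Sham model.} Put $F=\sqrt w$ and $T=2\sum_i\|\nabla(F\phi_i)\|_2^2$. Lemma \ref{L:harnack} gives $|\nabla F|^2\le Cw/a^2$. Testing \eqref{KS} with $2w\phi_i$ and summing gives
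$$
   IQ+\tfrac12T+\int w\,\bigl(G\rho-V+v_{xc}(\rho)\bigr)\,d\nu\le CS .
$$
Smearing gives $\int wG\rho\,d\nu\ge\int\hb_0\,d\nu-Y$. Lemma \ref{L:nuclei} and \eqref{xcbd} then lead to \eqref{almost} again. Next, multiply the elementary inequality $\rho\le\Lambda^{-1}\ell^2\rho^{5/3}+\Lambda^{3/2}\ell^{-3}$ by $t\hb/\ell$ and integrate over $\{a=\ell\}$. By \eqref{LT} and Lemma \ref{L:hardy},
$$
   S-S_{nuc}\le\frac C\Lambda(T+S)+\frac{C\Lambda^{3/2}}{k}\,S .
$$
So \eqref{pauli} holds for $k\ge\Lambda^{5/2}$, and we conclude as before. \qed
\\[2mm]
From now on $k$ and $\tau$ are fixed, and constants may depend on them.

\subsection{The universal bound}

\begin{theorem} \label{T:ion} (Universal bound on ionization energies) For every $\Omega$, $\mu$ and $N\ge1$, with $q=(Z-N)_+$,
\be \label{main}
   E_{N-1}-E_N\le C\,\frac{(1+q)^2}{\min\{N,1+q\}^{2/3}} ,
\ee
where $C$ is an absolute constant. For every solution of the Kohn-Sham equations \eqref{KS}, $-\eps_H$ obeys the same bound, with $C$ depending only on $c_{xc}$ and $p$.
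\end{theorem}
{\bf Proof} Suppose first that $N\le k$, so that $Z\le k+q$. In the Schr\"odinger model, \eqref{hyd} gives $I\le Z^2/2$. In the Kohn-Sham model, \eqref{hyd} and \eqref{xcbd} with $F=1$ give $N\eps_H\ge2\sum_i\eps_i\ge-N(Z^2+c_*)$. In both cases the claim follows.

Now let $N>k$. We may assume $I>c_*$. Put $N_*=\min\{N,1+q\}$, and take $h_0=1$ and $t=(\tau/k)N_*^{-2/3}$. Then $D\le q$. By Lemma \ref{L:size}, $Y\le\sqrt{SQ}/t$ and $\sqrt{SQ}\ge cN_*^{1/3}$. Since $(I-c_*)Q+S\ge2\sqrt{I-c_*}\sqrt{SQ}$, inequality \eqref{removal} gives
$$
   2\bigl(\sqrt{I-c_*}-t^{-1}\bigr)\av{\sqrt{SQ}}\le q .
$$
Therefore $\sqrt{I-c_*}\le CN_*^{2/3}+CqN_*^{-1/3}\le C(1+q)N_*^{-1/3}$. \qed

\begin{corollary} \label{C:neutral} (Neutral matter) Let $\Omega=\R^3$ and $N=Z$ in the Schr\"odinger model. With an absolute constant $C$: \\[1mm]
a) $0\le I\le C$ and $0\le A\le C$, and every eigenvalue of $H_N$ below the essential spectrum is at most $E_N+C$. \\[1mm]
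b) $E_{N-m}-E_N\le Cm^{7/3}$ for $1\le m\le N$. \\[1mm]
c) The ionization energies of all neutral systems form a bounded interval with left endpoint $0$.
\end{corollary}
{\bf Proof} Adding a spread-out electron far away shows that the essential spectrum of $H_N$ starts at or below $E_{N-1}$, and that $I,A\ge0$. So a) is \eqref{main} for $N$ and $N+1$. For b), sum \eqref{main} over the successive ions:
$$
   \sum_{q=0}^{m-1}\Bigl((1+q)^{4/3}+\frac{(1+q)^2}{(N-q)^{2/3}}\Bigr)\le m^{7/3}+m^2\sum_{j=1}^mj^{-2/3}\le4m^{7/3}.
$$
For c), note that $I\le\sup V$, which is arbitrarily small for the uniform measure $\mu'$ of mass $Z$ on a large ball. The energies for the signed measures $(1-s)\mu+s\mu'$ are finite and concave in $s\in\R$, hence continuous. So $s\in[0,1]$ produces all intermediate values of $I$. \qed
\\[2mm]
The exponent in b) cannot be lowered, since the total energy of a neutral atom is of order $Z^{7/3}$ \cite{LS77}. By \cite{OA26b}, it is also optimal when $1\ll m\ll Z$. At the other extreme, $N=1$, a point nucleus has $I=\frac12(1+q)^2$, which matches \eqref{main}.

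\section{Bandgaps}
In $\R^3$ we have $g\le I$, because an added electron can stay far away. In a container, such as the photovoltaic element of \cite{FK18}, this is impossible, and both $I$ and $A$ may be very negative. We show that one nucleus-free ball still suffices to bound their difference. The first step compares the electrostatic potential with the ionization energy.

\begin{lemma} \label{L:pot} (Upper bound on the potential) In both models, if $N\ge Z$ and $0<s\le1$, then for almost every $z$,
$$
   U(z)\le-I+\frac Cs+\int_{B(z,s)}\frac{\rho(x)}{|x-z|}\,dx .
$$
\end{lemma}
{\bf Proof} By Theorem \ref{T:ion}, $I\le C$. If $N\le k$, the claim follows from $U\le G\rho$. Otherwise use \eqref{removal} with $h_0=Gf$ and $t=\tau/k$. We have $2Y\le S+Q/t^2$ by Lemma \ref{L:size}, and $Q\le1$ by Lemma \ref{L:green}. Hence, for a constant $C\ge\max\{I,\,c_*+t^{-2}\}$,
$$
   -\av D\le(C-I)\av Q\le C-I .
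$$
On the other hand, by Newton's theorem and \eqref{overlap},
\begin{align*}
   -D&\ge\int f(z)\Bigl(G\nu(z)-V(z)-\int_{\{x : z\in B_x\}}\frac{d\nu(x)}{|x-z|}\Bigr)dz \\
     &\ge\int f(z)\Bigl(G\nu(z)-V(z)-\frac ks-\int_{B(z,s)}\frac{d\nu(x)}{|x-z|}\Bigr)dz .
\end{align*}
Taking expectations replaces $\nu$ by $\rho\,dx$. The claim follows since the probability density $f$ is arbitrary. \qed
\\[2mm]
Now let $\Omega$ contain a ball $B(z_0,\delta)$ with $\mu(B(z_0,\delta))=0$. We write $B(r)=B(z_0,r)$ and
$$
   \psi=-A-U, \;\;\; \mbox{ so that } \;\; \Delta\psi=4\pi\rho \; \mbox{ in } B(\delta).
$$
Physically, $\psi$ is the kinetic energy available to an added electron. It cannot be large unless many electrons are nearby.

\begin{lemma} \label{L:insert} (Adding an electron) In the Schr\"odinger model, if $B(z,3s)\subset B(\delta)$, then
$$
   \psi(z)\le Cs^{-2}\Bigl(1+\int_{B(z,3s)}\rho\Bigr)^{2/3}.
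$$
\end{lemma}
{\bf Proof} For antisymmetric $\Phi\in H_0^1(\Omega^N)$ put
$$
   \calD(\Phi,z)=\Bigl\langle\Phi,\Bigl(H_N-E_{N+1}+\sum_j\frac1{|x_j-z|}-V(z)\Bigr)\Phi\Bigr\rangle .
$$
This is superharmonic in $z\in B(\delta)$, and $\calD(\Psi,z)=-\psi(z)$. Fix $L\ge1$. Let $\alpha(s)\ge0$ be the least number such that $\calD(\Phi,z)\ge-\alpha(s)\|\Phi\|_2^2$ whenever $B(z,2s)\subset B(\delta)$ and $\Phi$ has at most $L$ electrons in $B(z,2s)$. Trivially $\alpha(s)\le|A|+Z/s$.

Take such $\Phi$ and $z$, and let $r=s/(4L^{1/3})$. For $y\in B(z,s)$ choose functions $f_y,g_y$ of $\min_j|x_j-y|$ with $f_y^2+g_y^2=1$ and gradients at most $C/r$, such that $f_y=0$ if this distance is at most $r$, and $g_y=0$ if it is at least $2r$. Superharmonicity and the IMS localization formula give
$$
   \calD(\Phi,z)\ge\frac1{|B(z,s)|}\int_{B(z,s)}\bigl(\calD(f_y\Phi,y)+\calD(g_y\Phi,y)\bigr)dy-Cr^{-2}\|\Phi\|_2^2 .
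$$
The state $f_y\Phi$ has no electron in $B(y,r)$. Its wedge product with a radial orbital supported in that ball is a trial state for $E_{N+1}$ without exchange terms. By Newton's theorem this gives $\calD(f_y\Phi,y)\ge-Cr^{-2}\|f_y\Phi\|_2^2$.

For the other part, $\calD(g_y\Phi,y)\ge-\alpha(s/2)\|g_y\Phi\|_2^2$. On the support of $\Phi$, the average of $g_y^2$ over $y$ is at most $L(2r/s)^3=\frac18$. Hence
$$
   \alpha(s)\le CL^{2/3}s^{-2}+\tfrac18\alpha(s/2).
$$
Iterating, and using the trivial bound for the remainder, we get $\alpha(s)\le CL^{2/3}s^{-2}$.

Finally, let $\chi$ be a cut-off equal to $1$ on $B(z,2s)$ and supported in $B(z,3s)$, and put $\mathcal N=1+\sum_j\chi(x_j)^2$. Then $|\nabla_X\log\mathcal N|^2\le Cs^{-2}$. Take a smooth $\vartheta$ supported in $[-1,1]$ with $\sum_{i\in\mathbb Z}\vartheta(\cdot-i)^2=1$. The state $\Psi_i=\vartheta(\log\mathcal N-i)\Psi$ has at most $e^{i+1}$ electrons in $B(z,2s)$. By the IMS formula,
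$$
   \psi(z)\le Cs^{-2}+Cs^{-2}\sum_{i\ge0}e^{2i/3}\|\Psi_i\|_2^2\le Cs^{-2}\av{\mathcal N^{2/3}},
$$
and Jensen's inequality completes the proof. \qed

\begin{theorem} \label{T:gap} (Universal bound on bandgaps) Let $N\ge Z$, and suppose that $\Omega$ contains an open ball of radius $\delta$ carrying no nuclear charge. Then
$$
   E_{N+1}+E_{N-1}-2E_N\le C(1+\delta^{-4}),
$$
where $C$ is an absolute constant. For every solution of the Kohn-Sham equations \eqref{KS}, $\eps_L-\eps_H$ obeys the same bound, with $C$ depending only on $c_{xc}$ and $p$.
\end{theorem}
{\bf Proof} We may assume $\delta\le1$ and $g>0$. We derive a self-improving inequality for the finite quantity
$$
   J(r)=\int_{B(r)}(|\psi|+g).
$$
Fix $\delta/2\le r<r'\le\delta$, and put $s=(r'-r)/5$ and $J'=J(r')$. Let $0\le\chi\le1$ be smooth, equal to $1$ on $B(r)$ and supported in $B(r+s)$, with $|\nabla\chi|\le C/s$. Testing $\Delta\psi=4\pi\rho$ with a cut-off, and using that $\psi$ is subharmonic, gives
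\be \label{mass}
   m:=\int_{B(r+4s)}\rho\le Cs^{-2}J', \qquad \sup_{B(r+s)}\psi\le Cs^{-3}J' .
\ee
We claim that for every $\eta\in(0,1)$,
\be \label{upper}
   \int\chi^2\psi\le C\eta J'+C_\eta\,\delta^3s^{-2}(1+s^{-2}J')^{2/3}.
\ee
In the Schr\"odinger model this follows at once from Lemma \ref{L:insert} and \eqref{mass}.

In the Kohn-Sham model we have $\eps_L-H_\rho\le\sum_i(\eps_L-\eps_i)|\phi_i\rangle\langle\phi_i|$, with positive coefficients. We evaluate this on $\chi e^{i\xi\cdot x}$ and integrate over $|\xi|\le\kappa$. By Plancherel's theorem,
$$
   \frac{\kappa^3}{6\pi^2}\int\Bigl(\chi^2\bigl(\psi-v_{xc}(\rho)-\tfrac12\kappa^2\bigr)-\tfrac12|\nabla\chi|^2\Bigr)\le\sum_i(\eps_L-\eps_i)\|\chi\phi_i\|_2^2 .
$$
By \eqref{KS}, the right hand side equals
$$
   \frac12\int\chi^2\rho\,(\psi-v_{xc}(\rho))-\frac12\sum_i\|\nabla(\chi\phi_i)\|_2^2+\frac14\int|\nabla\chi|^2\rho ,
$$
which is at most $Cm(s^{-3}J'+s^{-2})$ by \eqref{xcbd} and \eqref{mass}. Also $\int\chi^2|v_{xc}(\rho)|\le C(\delta^3+\delta m^{2/3})$, by H\"older's inequality. The choice $\kappa^3=\eta^{-1}s^{-5}J'$ now gives \eqref{upper}.

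In both models, Lemma \ref{L:pot} with $\eta s$ in place of $s$ shows that $\psi\ge g-b$, where
$$
   b(z)=\frac C{\eta s}+\int_{B(z,\eta s)}\frac{\rho(x)}{|x-z|}\,dx, \qquad
   \int\chi^2b\le\frac{C\delta^3}{\eta s}+C\eta^2s^2m .
$$
It follows that $|\psi|+g\le2\psi+3b$. We integrate this against $\chi^2$ and use \eqref{mass} and \eqref{upper}. After fixing $\eta$ small and applying Young's inequality, we obtain
$$
   J(r)\le\tfrac12J(r')+C\delta^9(r'-r)^{-10}.
$$
As in \cite{GG82}, we iterate along the radii $r_i=\delta(1-\frac12(0.95)^i)$. The resulting series converges because $(0.95)^{-10}<2$. Thus $c\delta^3g\le J(\delta/2)\le C\delta^{-1}$. \qed
\\[2mm]
In \cite{FK18} the nuclei lie in a fixed compact subset of the open set $\Omega$, so a single $\delta>0$ works for all admissible controls and all electron numbers. Sufficiently large target gaps are therefore unattainable, however much nuclear charge is used. Some dependence on $\delta$ is necessary, since a helium atom squeezed into a small ball of radius $\delta$ has a gap of order $\delta^{-2}$. The power $\delta^{-4}$ is that of the Sommerfeld solution in Thomas-Fermi theory \cite{LS77}, and we do not know whether it is optimal here. Our method does not give realistic numerical constants. In particular, it leaves open whether helium maximizes the ionization energy among all neutral systems.

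\end{document}
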